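\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\H{\mathbb H}
\def\Pc{\mathcal P}
\def\Lc{\mathcal L}
\def\Hc{\mathcal H}
\def\Ec{\mathcal E}
\def\Ic{\mathcal I}
\def\Rc{\mathcal R}
\def\Sc{\mathcal S}
\def\Kc{\mathcal K}
\def\sT{\mathsf T}
\def\sS{\mathsf S}
\def\sF{\mathsf F}
\def\sD{\mathsf D}
\def\sV{\mathsf V}
\def\ii{\mathrm i}
\def\pa{\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
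\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}

\title{A H\"ormander theorem for Wasserstein PDEs with finite-dimensional common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that one additive Brownian common noise can regularize a second-order equation on the Wasserstein space in all of its infinitely many directions. We consider the conditional law of a McKean--Vlasov diffusion on the torus $\T^d$ with nondegenerate idiosyncratic noise, an analytic external drift, and an analytic pair interaction. Under a finite Lie bracket condition on the translates of the drift, its semigroup maps every bounded measurable function on $\Pc(\T^d)$ to a $C^\infty$ function. The derivatives are bounded by $\exp(Ct^{-1}\log^4(e/t))$, and this rate is optimal up to the logarithm. In every dimension the condition holds for generic analytic potentials with the usual $d$-dimensional common noise, and for explicit potentials with a scalar common noise. The noise and the potential may be arbitrarily small. The main difficulty is that brackets of unbounded length are needed, so that their cost must be controlled. We do this through a Remez inequality for iterated integrals along a Brownian path. As applications, we show that viscosity solutions of the Kolmogorov equation are smooth, that value functions of a class of partially observed control problems are regular for merely measurable costs, and that the conditional law converges exponentially fast in total variation for every analytic interaction.
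\end{abstract}

{\small
\noindent\textbf{\textit{Keywords:}} Wasserstein space; common noise; hypoellipticity; strong Feller property; McKean--Vlasov dynamics; Malliavin calculus; Lamperti transform.

\smallskip
\noindent\textbf{\textit{2020 Mathematics Subject Classification:}} Primary 35R15, 35H10; Secondary 60H07, 60H15, 49N80, 93E20.}

\tableofcontents

\section{Introduction}\label{sec:intro}

When a population of diffusions is exposed to a common source of randomness, or when a signal is only partially observed, the natural state variable is a conditional law. Expectations and value functions then solve second-order equations on a space of probability measures; see \cite{CDLL,CD2,Martini}. Their second-order part is the common-noise Hessian, which for additive noise is the partial Laplacian of Chow and Gangbo \cite{ChowGangbo}. It acts in finitely many directions of an infinite-dimensional space, and the existing theory accordingly treats these equations as degenerate. Classical solutions are built from smooth data. Otherwise one works with viscosity solutions, for which comparison principles were proved in \cite{BEZ,DJS,BEHZ1,BCEQTZ}. Our starting point is the paper of Bayraktar, Ekren, He, and Zhang \cite{BEHZ2}, where a Lamperti transform turns the Hessian into a second derivative in a single auxiliary variable. That transform displays the degeneracy very clearly.

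A basic question is whether a second-order operator on the Wasserstein space can \emph{create} regularity, as the Laplacian does on $\R^d$. The positive answers known to us use infinitely many Brownian motions. Delarue \cite{Delarue} restores uniqueness in mean field games by an infinite-dimensional forcing, and Marx \cite{Marx} regularizes McKean--Vlasov equations on the line by a Brownian sheet. The closest result to ours is that of Delarue and Hammersley \cite{DH}. They construct a reflected stochastic heat equation on quantile functions whose semigroup maps bounded functions on $\Pc_2(\R)$ to Lipschitz functions. Their construction is specific to dimension one, and Delarue and Ouknine \cite{DO} point to its extension as the missing ingredient in higher dimension. Finite-dimensional noise is known to help when the law enters through finitely many statistics, as in \cite{CJ}. It has not been expected to regularize in all directions of the measure argument; see \cite[Section~1.1]{Marx}.

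This paper shows that it does, and that the ordinary additive noise is enough. We consider
\begin{equation}\label{eq:sde}
 dX_t=\big(b(X_t)+K*\mu_t(X_t)\big)dt+\sqrt{2\nu}\,dB_t+\sigma\,dW_t,
 \qquad \mu_t=\mathrm{Law}(X_t\mid W),
\end{equation}
on $\T^d$, where $\nu>0$, the matrix $\sigma\in\R^{d\times q}$ is constant, and $b,K$ are analytic. Put $P_tF(\mu)=\E[F(\mu_t)\mid\mu_0=\mu]$. If $b=0$, the common noise only translates the population and there is no smoothing. If $b\ne0$, the noise moves the population relative to the external field. The population then feels many translates of $b$, and their Lie brackets can generate all vector fields on the torus. The simplest example is
\[
 dX_t=(\cos X_t+\cos 2X_t)\,dt+dB_t+dW_t \qquad\text{on }\T .
\]

Our first contribution is a quantitative nondegeneracy estimate for Brownian paths, Lemma~\ref{lem:remez}. To reach the Fourier mode $k$ one needs brackets of length about $|k|$. Iterating Norris's lemma \cite{Norris} through $n$ brackets gives a H\"older exponent that is exponentially small in $n$, and the dissipation cannot compensate for this loss. Our lemma treats all brackets of length $n$ at once and loses only a factor $n^{Cn}$. It is uniform over a subspace of coefficients, so it also applies when the coefficients anticipate the noise.

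Our second and main contribution is Theorem~\ref{thm:main}. Under a bracket condition that involves finitely many Fourier modes, $P_tF$ is $C^\infty$ on $\Pc(\T^d)$ for every bounded Borel $F$, and
\[
 \|D^pP_tF\|\le \exp\big(C_p\,t^{-1}\log^4(e/t)\big)\|F\|_\infty,\qquad 0<t\le1,\quad p\ge1 .
\]
In particular, $(\mu_t)$ is strong Feller. One may take $q=1$ in every dimension, and there is no size condition on $\sigma$, $b$ or $K$. To our knowledge, this is the first smoothing result of this kind on $\Pc(\T^d)$ for $d\ge2$, and the first in any dimension with finitely many Brownian motions. In contrast with \cite{DH}, the bound is not integrable at $t=0$. This is unavoidable for \eqref{eq:sde}, since the best constant is at least $e^{c/t}$.

The theorem can be viewed as an infinite-dimensional version of H\"ormander's theorem \cite{Hormander}. For stochastic PDEs with finitely many noises, bracket conditions are known to give densities for finite-dimensional projections \cite{Ocone,BT,MP,GH}. They also give the \emph{asymptotic} strong Feller property of Hairer and Mattingly \cite{HM06,HM11}, a long-time substitute for smoothing. The strong Feller property itself is known when all high modes are forced \cite{EH}, and for linear equations with additive noise it amounts to null controllability \cite{DPZ}. We borrow two ideas from this literature: the regularized inversion of the Malliavin matrix from \cite{HM06}, and the use of pathwise bounds for Wiener polynomials with anticipating coefficients from \cite{MP,HM11}. Our iteration over shrinking time intervals is modeled on the method of Lebeau and Robbiano \cite{LR} for controlling the heat equation.

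The paper is organized as follows. Section~\ref{sec:transform} introduces the equation, its augmented form, and the bracket condition. Section~\ref{sec:smoothing} proves the smoothing theorem. Section~\ref{sec:applications} contains applications to viscosity solutions, controlled filtering, and long-time behavior. Section~\ref{sec:lamperti} discusses state-dependent noise and the sharpness of the result. Appendix~\ref{app:remez} proves the Remez inequality, and Appendix~\ref{app:flow} proves the deterministic flow estimates.

\subsection{Notation}

Let $\T^d=(\R/2\pi\Z)^d$ with normalized Lebesgue measure, and let $e_1,\dots,e_d$ be the standard basis of $\R^d$. We write $\langle f,\mu\rangle$ for the bilinear pairing of functions and distributions, and $\hat\mu(k)=\langle e^{-\ii k\cdot x},\mu\rangle$. The Sobolev norms are $\|f\|_s^2=\sum_k(1+|k|^2)^s|\hat f(k)|^2$.

We fix $s>d/2+1$, put $\H=H^{-s}(\T^d;\R)$, and denote by $\H_0$ the subspace of elements of total mass zero. The set $\Pc=\Pc(\T^d)$ is compact and convex in $\H$. The norm of $\H$ metrizes weak convergence on $\Pc$, and $\|\mu-\mu'\|_{-s}\le C\,\mathcal W_1(\mu,\mu')$. For $y\in\R^d$, the translation $\sT_y\mu=(\mathrm{id}+y)_\#\mu$ is a linear isometry of $\H$ preserving $\Pc$ and $\H_0$.

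For $\lambda\ge0$ we use the analytic norm and its dual,
\[
 |f|_\lambda=\sum_ke^{\lambda|k|}|\hat f(k)|,\qquad |m|^*_\lambda=\sup_ke^{-\lambda|k|}|\hat m(k)| .
\]
Thus $|m|_0^*=1$ for $m\in\Pc$, and the triangle inequality gives
\begin{equation}\label{eq:products}
 |fg|_\lambda\le|f|_\lambda|g|_\lambda,\qquad |fm|_\lambda^*\le|f|_\lambda|m|^*_\lambda,\qquad |f*m|_\lambda\le|f|_{2\lambda}|m|_\lambda^* .
\end{equation}
For a complex vector, $|\zeta|_\infty$ is the largest modulus of a coordinate. Positive constants $C,c$ may change from line to line. Unless stated otherwise, they depend only on $d,q,\nu,\sigma,b,K,s$.

\subsection{Measure derivatives}

Let $C_b^\infty(\H)$ be the space of functions on $\H$ with bounded Fr\'echet derivatives of all orders. For such a function, set $[F]_0=\sup_\Pc|F|$ and
\[
 [F]_p=\sup\big\{|D^pF(\mu)[\rho_1,\dots,\rho_p]|:\ \mu\in\Pc,\ \rho_j\in\H_0,\ \|\rho_j\|_{-s}\le1\big\},\qquad p\ge1.
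\]
These seminorms depend only on $F|_\Pc$, because $\Pc-\mu$ spans a dense subspace of $\H_0$. We say that $F\in C^\infty(\Pc)$ if, for every $s>d/2+1$, it is the uniform limit on $\Pc$ of a sequence in $C_b^\infty(H^{-s})$ that is Cauchy for every $[\cdot]_p$. Such an $F$ has linear functional derivatives of all orders,
\[
 \delta_\mu^pF(\mu,x_1,\dots,x_p)=D^pF(\mu)[\delta_{x_1}-\mu,\dots,\delta_{x_p}-\mu],
\]
and they are smooth in $x_1,\dots,x_p$. The Lions derivatives are $D_\mu F=\nabla_x\delta_\mu F$, $D_{x\mu}F=\nabla_x^2\delta_\mu F$ and $D^2_{\mu\mu}F=\nabla_{x_1}\nabla_{x_2}\delta^2_\mu F$.

\section{The common-noise Hessian and the bracket condition}\label{sec:transform}

\subsection{The Wasserstein PDE}

In \eqref{eq:sde}, $B$ and $W$ are independent Brownian motions of dimensions $d$ and $q$, and $X_0$ is independent of both.

\begin{assumption}\label{ass:analytic}
We have $\nu>0$, and $b,K:\T^d\to\R^d$ are real analytic. We fix $r\in(0,1]$ with $|b|_{4r}+|K|_{4r}<\infty$.
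\end{assumption}

The Kolmogorov equation of the conditional law is
\begin{equation}\label{eq:kolmogorov}
 \pa_tu=\Lc u:=\int\big((b+K*\mu)\cdot D_\mu u+\nu\tr D_{x\mu}u\big)\,d\mu+\frac12\Hc_\sigma u,
\end{equation}
with the common-noise Hessian
\[
 \Hc_\sigma u=\iint\tr\big(\sigma\sigma^\top D^2_{\mu\mu}u\big)\,d\mu\,d\mu+\int\tr\big(\sigma\sigma^\top D_{x\mu}u\big)\,d\mu .
\]

\subsection{The translation flow and the augmented equation}

We use the change of variables of \cite{BEZ,BEHZ2}. For $z\in\R^q$, put $b_z=b(\cdot+\sigma z)$ and
\begin{equation}\label{eq:A}
 A_z(m)=\nu\Delta m-\dv(b_z\,m)-\dv\big((K*m)\,m\big).
\end{equation}
The function $\bar u(t,m,z)=u(t,\sT_{\sigma z}m)$ satisfies
\[
 \pa_t\bar u=\tfrac12\Delta_z\bar u+D_m\bar u\,[A_z(m)] .
\]
This equation has H\"ormander's form, with noise fields $\pa_i=\pa/\pa z^i$ and drift $A_z$.

For a continuous path $w$ with $w_0=0$, let $m_t=m_t(\mu,w)$ solve
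\begin{equation}\label{eq:pathwise}
 \pa_tm_t=A_{w_t}(m_t),\qquad m_0=\mu\in\Pc .
\end{equation}
It is the law of the McKean--Vlasov diffusion with drift $b_{w_t}+K*m_t$ and noise $\sqrt{2\nu}B$, so it stays in $\Pc$. Given $W$, the process $X_t-\sigma W_t$ is such a diffusion. Therefore
\[
 \mu_t=\Phi_t(\mu,W),\qquad\text{where}\qquad \Phi_t(\mu,w)=\sT_{\sigma w_t}m_t(\mu,w).
\]
The map $\Phi$ is continuous and satisfies $\Phi_{t+u}(\mu,w)=\Phi_u(\Phi_t(\mu,w),w_{t+\cdot}-w_t)$. Hence $(P_t)$ is a Markov semigroup, strongly continuous on $C(\Pc)$.

Let $J_{t,u}$ be the propagator of the linearized equation $\pa_u\rho=DA_{w_u}(m_u)\rho$. For $\tau\in(0,1]$, let $\Kc$ be the Hilbert space of $h\in H^1(0,\tau;\R^q)$ with $h_0=h_\tau=0$, normed by $\|\dot h\|_{L^2}$. By Lemma~\ref{lem:flow}, the derivative of $m_\tau$ in $\mu$ is $J=J_{0,\tau}$, and its derivative in $w$ in the direction $h\in\Kc$ is
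\begin{equation}\label{eq:R}
 \Rc h=\sum_{i=1}^q\int_0^\tau J_{t,\tau}\,\pa_iA_{w_t}(m_t)\,h^i_t\,dt\in\H_0 .
\end{equation}

\subsection{The bracket condition}

Let $\mathfrak t$ be the complex vector space of the fields $\int b_z\,\pi(dz)$, where $\pi$ is a compactly supported complex measure on $\R^q$ with $\pi(\R^q)=0$. Let $\mathfrak g$ be the Lie algebra generated by $\mathfrak t$ for the bracket $[\xi,\xi']=(\xi\cdot\nabla)\xi'-(\xi'\cdot\nabla)\xi$.

\begin{assumption}\label{ass:hormander}
The algebra $\mathfrak g$ contains $e^{\ii k\cdot x}e_j$ for all $j$ and all $k\in\Z^d$ with $|k|_\infty\le2$.
\end{assumption}

The assumption does not involve $\nu$ or $K$, and it is unchanged when $b$ or $\sigma$ is multiplied by a nonzero number. It is checked with the identity
\begin{equation}\label{eq:witt}
 [e^{\ii k\cdot x}v,\,e^{\ii k'\cdot x}v']=\ii\,e^{\ii(k+k')\cdot x}\big((v\cdot k')v'-(v'\cdot k)v\big).
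\end{equation}

\begin{proposition}[Examples]\label{prop:examples}
Suppose that either $\sigma$ has rank $d$, or $b$ is a trigonometric polynomial and $k\mapsto\sigma^\top k$ is injective on $\Z^d$. Then Assumption~\ref{ass:hormander} holds in each of the following cases:
\begin{enumerate}[(i)]
\item $d=1$, $\hat b(1)\ne0$ and $\hat b(2)\neq0$;
\item $b=-\nabla V$ and $\hat V(k)\ne0$ for $0<|k|_\infty\le3$.
\end{enumerate}
\end{proposition}

The injectivity condition allows a scalar noise, $q=1$, provided the entries of $\sigma$ are rationally independent. Condition (ii) is open and dense among analytic potentials.

\begin{proof}
We first show that $\hat b(k)e^{\ii k\cdot x}\in\mathfrak t$ for $k\ne0$. If $\sigma$ has rank $d$, let $\pi$ be the image of the measure $e^{-\ii k\cdot y}dy$ on $[0,2\pi]^d$ under a right inverse of $\sigma$. In the other case, the characters $z\mapsto e^{\ii k'\cdot\sigma z}$, for $k'\in\operatorname{supp}\hat b\cup\{0\}$, are finitely many and linearly independent. A finitely supported $\pi$ therefore isolates any one of them.

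In case (i), the modes $\pm1,\pm2$ lie in $\mathfrak t$, and the bracket of the modes $1$ and $-1$ is a nonzero constant.

In case (ii), $e^{\ii k\cdot x}k\in\mathfrak g$ for $|k|_\infty\le3$. Fix $j$ and $k$ with $|k|_\infty\le2$. Choose $k'=\pm e_j$ with $k\cdot k'\le0$, and put $k''=k-k'$. Then $|k''|_\infty\le3$ and $k'\cdot k''\le-1$. By \eqref{eq:witt}, the bracket of $e^{\ii k'\cdot x}k'$ and $e^{\ii k''\cdot x}k''$ is a nonzero multiple of $e^{\ii k\cdot x}(k-2k')$. Subtracting $e^{\ii k\cdot x}k$ shows that $e^{\ii k\cdot x}e_j\in\mathfrak g$.
\end{proof}

All other modes are then reached at a controlled cost.

\begin{lemma}\label{lem:generate}
Under Assumption~\ref{ass:hormander}, there is a finite set $\mathfrak t_0\subset\mathfrak t$ with the following property. Every field $e^{\ii k\cdot x}e_j$ is a linear combination of brackets
\[
 [\xi_1,[\xi_2,\dots,[\xi_{l-1},\xi_l]\dots]],\qquad \xi_1,\dots,\xi_l\in\mathfrak t_0,\quad 1\le l\le C(1+|k|),
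\]
and the moduli of the coefficients add up to at most $C^{1+|k|}$.
\end{lemma}

\begin{proof}
Choose $\mathfrak t_0$ so that it generates the finitely many fields of Assumption~\ref{ass:hormander}, which we call elementary. If $|k_i|\ge3$ and $k'=\operatorname{sgn}(k_i)e_i$, then \eqref{eq:witt} gives
\[
 [e^{\ii k'\cdot x}k',\,e^{\ii(k-k')\cdot x}e_j]=\ii\,(|k_i|-1-\delta_{ij})\,e^{\ii k\cdot x}e_j,\qquad |k_i|-1-\delta_{ij}\ge1 .
\]
By induction, $e^{\ii k\cdot x}e_j=\kappa\,(\ad\eta_1)\cdots(\ad\eta_N)\eta_0$, with $|\kappa|\le1$, $N\le\sum_i|k_i|$, and elementary fields $\eta_0,\dots,\eta_N$. By the Jacobi identity, each $\ad\eta_i$ is one of finitely many noncommutative polynomials in the operators $\ad\xi$, $\xi\in\mathfrak t_0$. Expanding the product proves the claim.
\end{proof}

\section{A Remez lemma and smoothing}\label{sec:smoothing}

Let $\Ec_n$ be the space of families $\psi=(\psi_0,\dots,\psi_n)$, where $\psi_0\in\R$ and $\psi_l$ is a real polynomial of total degree at most $n$ on $(\R^q)^l$. Set
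\[
 \|\psi\|=\max_{l\le n}\ \sup_{\zeta\in\C^{ql},\,|\zeta|_\infty\le1}|\psi_l(\zeta)|,\qquad
 \Ic_\psi(t)=\sum_{l=0}^n\int_{0<t_1<\dots<t_l<t}\psi_l(W_{t_1},\dots,W_{t_l})\,dt_1\cdots dt_l .
\]
The following lemma is proved in Appendix~\ref{app:remez}.

\begin{lemma}[Remez inequality along a Brownian path]\label{lem:remez}
For every integer $\kappa\ge1$ there are $C$ and $n_0$, depending only on $q$ and $\kappa$, with the following property. Let $n\ge n_0$, and let $\Sc\subset\Ec_n$ be a linear subspace of dimension at most $n^\kappa$. Then, with probability at least $1-e^{-n}$, we have $\sup_{t\le1}|W_t|_\infty\le n$ and
\[
 \|\psi\|\le n^{Cn}\sup_{t\le1}|\Ic_\psi(t)|\qquad\text{for all }\psi\in\Sc .
\]
\end{lemma}

It implies that a linear observable of $m_\tau$ which is insensitive to the noise is also insensitive to the initial law. What matters is that the two exponents below differ only by a logarithmic factor.

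\begin{proposition}[Observability]\label{prop:obs}
Under Assumptions~\ref{ass:analytic} and~\ref{ass:hormander}, there is $c_0\ge3$ with the following property. Let $\tau\in(0,1]$, $g\ge c_0/\tau$ and $\mu\in\Pc$, and take $w=W$ in \eqref{eq:pathwise}. With probability at least $1-e^{-g}$, every real $f\in H^s$ such that
\[
 \|f\|_s\le1,\qquad |\langle f,\Rc h\rangle|\le e^{-c_0g\log^2g}\|h\|_\Kc\quad\text{for all }h\in\Kc,
\]
satisfies $|\langle f,J\rho\rangle|\le e^{-g}\|\rho\|_{-s}$ for all $\rho\in\H_0$.
\end{proposition}

\begin{proof}
Let $n\ge6/\tau$ be a large integer, and put $\delta=n^{-a}$ and $t_0=\tau/3$. The exponent $a\ge4$ will be fixed at the end of Step~2. Until then the constants $C$ do not depend on $a$, although the lower bound on $n$ may. We assume that
\begin{equation}\label{eq:small}
 \|f\|_s\le1,\qquad|\langle f,\Rc h\rangle|\le\delta^n\|h\|_\Kc\quad\text{for all }h\in\Kc,
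\end{equation}
and we choose $n$ in terms of $g$ in Step~5. Let $f_t=J_{t,\tau}^*f$ be the adjoint state. By Lemmas~\ref{lem:flow} and~\ref{lem:analytic}, with $M=e^{C/\tau}$,
\begin{equation}\label{eq:M}
 \|f_t\|_s\le C\quad(t\le\tau),\qquad |f_t|_{2r}\le M\quad(t\le2\tau/3),\qquad m_{t_0}\ge 1/M .
\end{equation}

\medskip
\noindent\emph{Step 1: Expansion in brackets.}
Put $O^i(t)=\langle f_t,\pa_iA_{W_t}(m_t)\rangle$ and $I^i(t)=\int_{t_0}^tO^i(u)\,du$. Then $|O^i|\le C$ and $\langle f,\Rc h\rangle=\sum_i\int_0^\tau O^ih^i\,dt$. Given $t\in[t_0,t_0+\delta]$, let $h^i$ equal $1$ on $[t_0,t]$ and decrease linearly to $0$ over a length $\delta^{n/2}$ on each side, and let the other components of $h$ vanish. Then \eqref{eq:small} gives
\begin{equation}\label{eq:Ismall}
 |I^i(t)|\le\sqrt2\,\delta^{n-n/4}+C\delta^{n/2}\le C\delta^{n/2}.
\end{equation}

For polynomial maps of the variable $m$, write $[A,V](m)=DV(m)A(m)-DA(m)V(m)$, and define
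\begin{equation}\label{eq:V}
 V^i_{z_1,\dots,z_l}=[A_{z_1},[A_{z_2},\dots,[A_{z_{l-1}},\pa_iA_{z_l}]\dots]],\qquad l\ge1 .
\end{equation}
Fix $r_1\in(0,1]$ such that $|\sigma y|\le r$ whenever $|y|_\infty\le r_1$. By Lemma~\ref{lem:brackets}, these fields are holomorphic in $(z_1,\dots,z_l)$ on the strip $|\operatorname{Im}z_j|_\infty\le r_1$. On this strip,
\begin{equation}\label{eq:Lambda}
 |V^i_{z_1,\dots,z_l}(m)|_r^*\le\Lambda_l:=(l+1)^{Cl},\qquad m\in\Pc .
\end{equation}
By the same lemma, each such field $V$ satisfies $\frac d{dt}\langle f_t,V(m_t)\rangle=\langle f_t,[A_{W_t},V](m_t)\rangle$.

For a function $\varphi$, define
\[
 \Psi^i_l[\varphi](\zeta)=\big\langle\varphi,\,V^i_{W_{t_0}+\zeta_1,\dots,W_{t_0}+\zeta_l}(m_{t_0})\big\rangle,\qquad\text{so that}\qquad|\Psi_l^i[\varphi]|\le\Lambda_l|\varphi|_r\ \text{ on the strip}.
\]
Integrating the differential identity $n$ times gives, for $t\in[t_0,t_0+\delta]$,
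\begin{equation}\label{eq:expansion}
 \bigg|I^i(t)-\sum_{l=1}^n\int_{t_0<t_1<\dots<t_l<t}\Psi_l^i[f_{t_0}](W_{t_1}-W_{t_0},\dots,W_{t_l}-W_{t_0})\,dt_1\cdots dt_l\bigg|\le M\Lambda_{n+1}\delta^{n+1}.
\end{equation}
All these integrals are pathwise, so it does not matter that $f_{t_0}$ depends on the future of $W$.

\medskip
\noindent\emph{Step 2: The coefficients are small near the origin.}
Let $\psi_l^i[\varphi]$ be the Taylor polynomial of degree $n$ of $\Psi_l^i[\varphi]$ at $0$. Cauchy's estimates on complex lines through $0$ give
\begin{equation}\label{eq:taylor}
 |\Psi^i_l[\varphi]-\psi^i_l[\varphi]|(\zeta)\le2\Lambda_l|\varphi|_r\,(|\zeta|_\infty/r_1)^{n+1}\qquad\text{for }|\zeta|_\infty\le r_1/2 .
\end{equation}
For real $\varphi$, define $\tilde\psi^i[\varphi]\in\Ec_n$ by $\tilde\psi_0^i=0$ and $\tilde\psi^i_l[\varphi](\zeta)=\delta^l\psi^i_l[\varphi](\sqrt\delta\,\zeta)$. Let $\Sc^i$ be the set of the $\tilde\psi^i[\varphi]$, where $\varphi$ ranges over real trigonometric polynomials with frequencies $|k|_\infty\le n^2$. This is a linear space of dimension at most $n^{3d}$. It depends only on $(m_{t_0},W_{t_0})$, so it is independent of the Brownian motion
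\[
 W'_u=\delta^{-1/2}(W_{t_0+\delta u}-W_{t_0}),\qquad u\le1 .
\]
We apply Lemma~\ref{lem:remez} to $W'$ and to each $\Sc^i$, conditionally on $(m_{t_0},W_{t_0})$. From now on we work on the resulting event. It has probability at least $1-qe^{-n}$ and does not depend on $f$.

Let $\bar f$ be the projection of $f_{t_0}$ onto the frequencies $|k|_\infty\le n^2$. By \eqref{eq:M}, for large $n$,
\begin{equation}\label{eq:tail}
 |f_{t_0}-\bar f|_r\le Me^{-rn^2}\le M\delta^n .
\end{equation}
The increments of $W$ in \eqref{eq:expansion} are at most $n\sqrt\delta\le r_1/2$. We replace $f_{t_0}$ by $\bar f$, and then $\Psi^i_l$ by $\psi^i_l$, and rescale time. By \eqref{eq:Ismall} and \eqref{eq:expansion}--\eqref{eq:tail}, the functional $\Ic$ computed along $W'$ satisfies
\[
 \sup_{u\le1}\big|\Ic_{\tilde\psi^i[\bar f]}(u)\big|\le Mn^{Cn}\delta^{n/2}.
\]
Lemma~\ref{lem:remez} yields $\|\tilde\psi^i[\bar f]\|\le Mn^{Cn}\delta^{n/2}$. Using \eqref{eq:taylor} and \eqref{eq:tail} once more,
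\[
 |\Psi_l^i[f_{t_0}](\zeta)|\le Mn^{C_1n}\delta^{n/2-l}\qquad\text{for }l\le n,\quad\zeta\in\C^{ql},\quad|\zeta|_\infty\le\sqrt\delta,
\]
where $C_1$ does not depend on $a$. We now fix $a=\max(4,8C_1)$, so that $n^{C_1n}\le\delta^{-n/8}$. Then
\begin{equation}\label{eq:local}
 |\Psi_l^i[f_{t_0}](\zeta)|\le M\delta^{n/4}\qquad\text{for }l\le n/8,\quad|\zeta|_\infty\le\sqrt\delta .
\end{equation}

\medskip
\noindent\emph{Step 3: Propagation of smallness.}
For each field in the set $\mathfrak t_0$ of Lemma~\ref{lem:generate}, fix a measure $\pi$ defining it. Choose $R\ge1$ so that all these measures are supported in $[-R,R]^q$. Let $l\le n/8$ and $\zeta\in[-R,R]^{ql}$, and consider the function of one complex variable
\[
 \phi(\lambda)=(M\Lambda_l)^{-1}\Psi^i_l[f_{t_0}](\lambda\zeta/R).
\]
It is bounded by $1$ for $|\operatorname{Im}\lambda|\le r_1$, and by $\delta^{n/4}$ for $|\lambda|\le\sqrt\delta$. Hadamard's three-circles theorem with radii $\sqrt\delta,r_1/2,r_1$ has exponent
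\[
 \frac{\log2}{\log(r_1/\sqrt\delta)}\ge\frac{2\log2}{\log(1/\delta)} .
\]
Hence $|\phi|\le2^{-n/2}$ on the disc of radius $r_1/2$ centered at $0$.

The same theorem with radii $r_1/4,r_1/2,r_1$ shows the following. If $|\phi|\le\eps$ on the disc of radius $r_1/2$ around a real point $x$, then $|\phi|\le\sqrt\eps$ on the disc of the same radius around $x+r_1/4$. A fixed number of such steps reaches $\lambda=R$. Therefore
\begin{equation}\label{eq:global}
 \sup_{[-R,R]^{ql}}|\Psi^i_l[f_{t_0}]|\le M\Lambda_le^{-cn}\qquad\text{for }l\le n/8 ,
\end{equation}
with $c$ independent of $l$ and $n$.

\medskip
\noindent\emph{Step 4: The bracket condition.}
For a field $\xi$ on the torus, put $\sV_\xi(m)=-\dv(\xi m)$ and $\xi^\circ=\xi(\cdot+\sigma W_{t_0})$. Then
\[
 [\sV_\xi,\sV_{\xi'}]=\sV_{[\xi,\xi']},\qquad\langle\varphi,\sV_\xi(m)\rangle=\langle\xi\cdot\nabla\varphi,m\rangle .
\]
Let $\xi=\int b_z\,\pi(dz)\in\mathfrak t_0$. Since $\pi$ has mass zero, the diffusion and interaction terms of \eqref{eq:A} cancel in the integrals below:
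\[
 \sV_{\xi^\circ}=\int A_{W_{t_0}+z}\,\pi(dz)=\sum_i\int\!\!\int_0^1z^i\,\pa_iA_{W_{t_0}+uz}\,du\,\pi(dz).
\]
Let $\theta=[\xi_1,[\dots,[\xi_{l-1},\xi_l]\dots]]$ with $\xi_j\in\mathfrak t_0$. Use the first formula for $\xi_1,\dots,\xi_{l-1}$ and the second for $\xi_l$. This expresses $\langle\theta^\circ\cdot\nabla f_{t_0},m_{t_0}\rangle$ as a sum over $i$ of integrals of $\Psi^i_l[f_{t_0}]$ over $[-R,R]^{ql}$, against measures of total variation at most $C^l$.

Translating $e^{\ii k\cdot x}e_j$ only multiplies it by a number of modulus one. So Lemma~\ref{lem:generate} and \eqref{eq:global} give
\[
 |\langle e^{\ii k\cdot x}\pa_{x_j}f_{t_0},m_{t_0}\rangle|\le M(2+|k|)^{C(1+|k|)}e^{-cn}\qquad\text{if }C(1+|k|)\le n/8 .
\]
For a small enough constant $c'>0$ and large $n$, the right side is at most $Me^{-cn/2}$ whenever $|k|\le c'n/\log n$.

\medskip
\noindent\emph{Step 5: Conclusion.}
Expand one factor $\nabla f_{t_0}$ in Fourier series. Use Step~4 for $|k|\le c'n/\log n$, and the analytic bound in \eqref{eq:M} for the other frequencies. This gives
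\[
 \int|\nabla f_{t_0}|^2\,dm_{t_0}\le\sum_{k,j}|\widehat{\pa_{x_j}f_{t_0}}(k)|\,|\langle e^{\ii k\cdot x}\pa_{x_j}f_{t_0},m_{t_0}\rangle|\le CM^2e^{-cn/\log n}.
\]
Since $m_{t_0}\ge1/M$, the function $\tilde f=f_{t_0}-\hat f_{t_0}(0)$ satisfies $\|\tilde f\|_0^2\le CM^3e^{-cn/\log n}$. Also $\|\tilde f\|_s^2\le\|\tilde f\|_0\|\tilde f\|_{2s}$ and $\|\tilde f\|_{2s}\le CM$. For $\rho\in\H_0$ we have $J_{0,t_0}\rho\in\H_0$, and hence, for some $c_1\in(0,1]$,
\[
 |\langle f,J\rho\rangle|=|\langle\tilde f,J_{0,t_0}\rho\rangle|\le CM^2e^{-c_1n/\log n}\|\rho\|_{-s}.
\]
Take $n=\lceil8c_1^{-1}g\log g\rceil$. If $c_0$ is large and $g\ge c_0/\tau$, then $n$ meets all the lower bounds above, and
\[
 c_1n/\log n\ge4g,\qquad CM^2\le e^{3g},\qquad qe^{-n}\le e^{-g},\qquad\delta^n=e^{-an\log n}\ge e^{-c_0g\log^2g}.
\]
The last inequality shows that the hypothesis of the proposition implies \eqref{eq:small}. The other three give its conclusion.
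\end{proof}

\begin{theorem}[Smoothing]\label{thm:main}
Under Assumptions~\ref{ass:analytic} and~\ref{ass:hormander}, $P_tF\in C^\infty(\Pc)$ for every bounded Borel function $F:\Pc\to\R$ and every $t>0$. For each $s>d/2+1$ and $p\ge1$ there is a constant $C_p$ such that
\begin{equation}\label{eq:main}
 [P_tF]_p\le\exp\big(C_p\,t^{-1}\log^4(e/t)\big)\,\|F\|_\infty,\qquad0<t\le1 .
\end{equation}
In particular, the law of $\mu_t$ is Lipschitz in total variation with respect to $\mu_0$ in the distance $\mathcal W_1$.
\end{theorem}

\begin{proof}
In Steps 1 and 2 we take $F\in C_b^\infty(\H)$. By Lemma~\ref{lem:flow}, $P_tF$ is again the restriction of such a function, and $\sup_{t\le1}[P_tF]_p<\infty$.

\medskip
\noindent\emph{Step 1: An estimate over one time step.}
We claim that, for $\tau\in(0,1]$ and $g\ge c_0/\tau$,
\begin{equation}\label{eq:onestep}
 [P_\tau F]_p\le e^{L_pg\log^2g}\sum_{j<p}[F]_j+L_pe^{-g}[F]_p,
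\end{equation}
where $L_p\ge1$ does not depend on $F$, $\tau$ or $g$. Constants in this step may depend on $p$.

Fix $\mu\in\Pc$ and unit vectors $\rho_1,\dots,\rho_p\in\H_0$. Put $\tilde F=F\circ\sT_{\sigma W_\tau}$, so that $[\tilde F]_j=[F]_j$ and $P_\tau F(\mu)=\E\tilde F(m_\tau)$. By the chain rule and Lemma~\ref{lem:flow},
\begin{equation}\label{eq:chain}
 \Big|D^pP_\tau F(\mu)[\rho_1,\dots,\rho_p]-\E\,D^p\tilde F(m_\tau)[J\rho_1,\dots,J\rho_p]\Big|\le C\sum_{j<p}[F]_j .
\end{equation}
Let $\beta=e^{-2c_0g\log^2g}$, and let $\Rc^*$ be the Hilbert adjoint of $\Rc:\Kc\to\H_0$. Decompose
\[
 J\rho_1=\Rc h+\varrho,\qquad h=\Rc^*(\beta+\Rc\Rc^*)^{-1}J\rho_1,\qquad\varrho=\beta(\beta+\Rc\Rc^*)^{-1}J\rho_1 .
\]

We first bound $\varrho$. For a unit vector $\phi\in\H_0$, the vector $\eta=\beta(\beta+\Rc\Rc^*)^{-1}\phi$ satisfies $\|\eta\|_{-s}\le1$ and $\|\Rc^*\eta\|_\Kc\le\sqrt\beta$, by the spectral theorem. Represent the functional $(\eta,\cdot)_\H$ by a function $f\in H^s$ of the same norm. On the event of Proposition~\ref{prop:obs},
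\[
 |(\phi,\varrho)_\H|=|\langle f,J\rho_1\rangle|\le e^{-g}.
\]
Off this event, $\|\varrho\|_{-s}\le C$. Hence $\E\|\varrho\|_{-s}\le Ce^{-g}$, and the contribution of $\varrho$ to \eqref{eq:chain} is at most $Ce^{-g}[F]_p$.

For the contribution of $\Rc h$, we condition on $W_\tau$. This fixes $\tilde F$ and leaves a Brownian bridge, whose Cameron--Martin space is $\Kc$. By Lemma~\ref{lem:flow}, $h$ is a smooth function of the path for the supremum norm, with
\[
 \|h\|_\Kc+\|D_wh\|\le C\beta^{-2}.
\]
The Hilbert--Schmidt norm of $D_wh$ on $\Kc$ obeys the same bound. Indeed, its square is the mean of $\|D_wh[Z]\|_\Kc^2$ over an independent bridge $Z$. Gaussian integration by parts and the $L^2$ bound for the Skorokhod integral \cite[Section~1.3]{Nualart} now give
\[
 \big|\E\big[D_w\Gamma[h]\,\big|\,W_\tau\big]\big|\le\|\Gamma\|_\infty\,\E\big[\|h\|_\Kc^2+\|D_wh\|_{\mathrm{HS}}^2\,\big|\,W_\tau\big]^{1/2}\le C\beta^{-2}\|\Gamma\|_\infty
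\]
for every bounded $C^1$ functional $\Gamma$ of the bridge with bounded derivative.

Take $\Gamma=D^{p-1}\tilde F(m_\tau)[J\rho_2,\dots,J\rho_p]$, so that $|\Gamma|\le C[F]_{p-1}$. Then $D_w\Gamma[h]$ equals $D^p\tilde F(m_\tau)[\Rc h,J\rho_2,\dots,J\rho_p]$ plus terms in which one $J\rho_j$ is differentiated. These terms are bounded by $C\beta^{-2}[F]_{p-1}$. So the contribution of $\Rc h$ is at most $C\beta^{-2}[F]_{p-1}$, and \eqref{eq:onestep} follows.

\medskip
\noindent\emph{Step 2: Iteration over shrinking intervals.}
Let $t$ be small, depending on $p$, and put $\theta=\log(1/t)\ge1$. Define
\[
 N=\lceil1152\,L_p\theta^2\rceil,\qquad g_j=\frac{4c_0N}t\Big(1+\frac jN\Big)^2,\qquad\tau_j=\frac{c_0}{g_j},\qquad j\ge0 .
\]
Then $\sum_j\tau_j\le t(1+N)/(4N)\le t/2$, so the times $t_j=t-\sum_{i<j}\tau_i$ lie in $[t/2,t]$. For small $t$ we also have $4c_0N\le1/t$, $g_j\ge72$ and $L_pe^{-g_j}\le e^{-g_j/2}$.

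Let $Q=\sup_{t/2\le u\le t}\sum_{j<p}[P_uF]_j$. Applying \eqref{eq:onestep} to $P_{t_{j+1}}F$ gives
\[
 [P_{t_j}F]_p\le e^{L_pg_j\log^2g_j}Q+e^{-g_j/2}[P_{t_{j+1}}F]_p .
\]
The sequence $[P_{t_j}F]_p$ is bounded, so iteration yields
\begin{equation}\label{eq:series}
 [P_tF]_p\le Q\sum_{j\ge0}\exp\Big(L_pg_j\log^2g_j-\frac12\sum_{i<j}g_i\Big).
\end{equation}
Since $\log g_j\le2\theta+2\log(1+j/N)$ and $\log^2(1+x)\le x$, we have $\log^2g_j\le8\theta^2+8j/N$.

For $j\ge N$ this gives $L_p\log^2g_j\le16L_p\theta^2j/N\le j/72$. Moreover,
\[
 \sum_{i<j}g_i\ge\frac j2\,g_{\lfloor j/2\rfloor}\ge\frac{jg_j}{18}.
\]
The exponent in \eqref{eq:series} is therefore at most $-jg_j/72\le-j$. For $j<N$ we have $g_j\le16c_0N/t$ and $\log^2g_j\le16\theta^2$, so the exponent is at most $C\theta^4/t$. Thus $[P_tF]_p\le e^{C\theta^4/t}Q$, with $C$ depending on $p$.

Since $[P_uF]_0\le[F]_0$, induction on $p$ proves \eqref{eq:main} for small $t$, with $[F]_0$ on the right side. The semigroup property extends it to all $t\le1$.

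\medskip
\noindent\emph{Step 3: Measurable data.}
By the Stone--Weierstrass theorem, restrictions of functions in $C_b^\infty(\H)$ are dense in $C(\Pc)$. The case $p=1$ and the convexity of $\Pc$ therefore give the Lipschitz bound in total variation. In particular, $P_{t/2}F$ is continuous for every bounded Borel $F$. Approximate it uniformly on $\Pc$ by functions $F_j\in C_b^\infty(\H)$. By Step~2, the sequence $P_{t/2}F_j$ is Cauchy for every $[\cdot]_p$, and its limit is $P_tF$. Since $s$ was arbitrary, the proof is complete.
\end{proof}

\section{Filtering and McKean--Vlasov applications}\label{sec:applications}

Assumptions~\ref{ass:analytic} and~\ref{ass:hormander} are in force throughout this section.

\subsection{Regularity of viscosity solutions}

We understand viscosity solutions in the Crandall--Lions sense. As test functions we only need those that are $C^1$ in time with values in $C^\infty(\Pc)$, so the result also covers any definition with more test functions.

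\begin{theorem}[Hypoellipticity]\label{thm:hypo}
For every bounded Borel $F$, the function $u(t)=P_tF$ is a classical solution of \eqref{eq:kolmogorov} on $(0,\infty)\times\Pc$. Every continuous viscosity solution $v$ of \eqref{eq:kolmogorov} on $(0,T)\times\Pc$ is classical, and $v(t)\in C^\infty(\Pc)$ for all $t\in(0,T)$.
\end{theorem}

\begin{proof}
For $s>d/2+2$, the conditional law is an It\^o process in $H^{-s}$ with bounded coefficients. It\^o's formula gives $P_hU=U+\int_0^hP_{t}\Lc U\,dt$ for $U\in C_b^\infty(H^{-s})$, and by approximation for $U\in C^\infty(\Pc)$. Taking $U=u(t)$ shows that $u$ is $C^1$ on $(0,\infty)$ with values in $C(\Pc)$, and that $\pa_tu=\Lc u$. By \eqref{eq:main} and the identity $u(t)=P_\eps u(t-\eps)$, it is also $C^1$ for every seminorm $[\cdot]_p$.

For the second claim, fix $0<t_0<t_1<T$ and let $u(t)=P_{t-t_0}v(t_0)$. This function is continuous on $[t_0,t_1]\times\Pc$ and is an admissible test function for $t>t_0$. Suppose that $v-u-\eps/(t_1-t)$ is positive somewhere. By compactness it has a maximum at some $t\in(t_0,t_1)$. The subsolution inequality then reads $\eps/(t_1-t)^2\le0$, which is false. Hence $v\le u$, and symmetrically $v\ge u$.
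\end{proof}

\subsection{Controlled filtering with measurable costs}

We next consider a partially observed problem of the type studied in \cite[Section~4.1]{BEHZ2}. The controller observes only the common noise and adds $\sigma\alpha_t$ to the drift in \eqref{eq:sde}. When $\sigma$ has rank $d$, this is an arbitrary common drift. The controlled conditional law is $\mu^\alpha_u=\Phi_u(\mu,W+\int_0^\cdot\alpha)$. For a bounded Borel function $G:\Pc\to\R$, let
\[
 v(t,\mu)=\inf_\alpha\E\Big[\int_0^{T-t}L(\mu_u^\alpha,\alpha_u)\,du+G(\mu^\alpha_{T-t})\Big].
\]
For example, $G$ may be the indicator of a set of forbidden distributions.

\begin{theorem}\label{thm:control}
\begin{enumerate}[(i)]
\item Let $L(\mu,\alpha)=|\alpha|^2/2$, with square-integrable controls that are progressive for the filtration of $W$. Then $v(t)\in C^\infty(\Pc)$ for $t<T$, and $v$ is a classical solution on $[0,T)\times\Pc$ of
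\[
 -\pa_tv=\Lc v-\frac12\Big|\sigma^\top\!\int D_\mu v\,d\mu\Big|^2 .
\]
\item Let the controls take values in a compact set $\mathsf A\subset\R^q$, and let $L$ be bounded, Borel in $\mu$ and continuous in $\alpha$. Use the weak formulation, in which $\alpha$ acts through Girsanov's change of measure. Then, for every $t<T$ and $\gamma\in(0,1/2)$, there is $C$ such that
\[
 |v(t,\mu)-v(t,\mu')|\le C\,\Big(\log\big(2+\|\mu-\mu'\|_{-s}^{-1}\big)\Big)^{-\gamma}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The Bou\'e--Dupuis formula \cite{BD} states that
\[
 -\log\E e^{-\Gamma(W)}=\inf_\alpha\E\Big[\frac12\int|\alpha|^2+\Gamma\Big(W+\int_0^\cdot\alpha\Big)\Big]
\]
for every bounded Borel functional $\Gamma$. Hence $v(t)=-\log P_{T-t}e^{-G}$. The claim follows from Theorem~\ref{thm:hypo} and the chain rule.

(ii) Let $H(\mu,z)=\min_{\alpha\in\mathsf A}(L(\mu,\alpha)+\alpha\cdot z)$, which is Lipschitz in $z$, and let $\mu_u=\Phi_u(\mu,W)$. By the verification theorem for backward SDEs \cite[Section~3]{EPQ}, $v(t,\mu)=Y_0$, where
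\[
 Y_u=G(\mu_{T-t})+\int_u^{T-t}H(\mu_{u'},Z_{u'})\,du'-\int_u^{T-t}Z_{u'}\cdot dW_{u'},\qquad\E\int_0^{T-t}|Z_u|^2du\le C.
\]
The Picard iterates for this equation depend measurably on $\mu$, so $v(t,\cdot)$ is bounded and Borel. The flow property of $\Phi$ and uniqueness give $Y_h=v(t+h,\mu_h)$. Consequently,
\[
 |v(t,\mu)-P_hv(t+h)(\mu)|\le\E\int_0^h|H(\mu_u,Z_u)|\,du\le C\sqrt h
\]
for $h\le\min(1,T-t)$. With $\eps=\|\mu-\mu'\|_{-s}$, Theorem~\ref{thm:main} gives
\[
 |v(t,\mu)-v(t,\mu')|\le C\sqrt h+C\eps\exp\big(C_1h^{-1}\log^4(e/h)\big).
\]
For small $\eps$, take $h=(\log(1/\eps))^{-2\gamma}$.
\end{proof}

\subsection{Long-time behavior of the conditional law}

Without common noise, a McKean--Vlasov equation can have a continuum of equilibria, and its relaxation can be slow at a phase transition. The next result requires no smallness or convexity of the interaction.

\begin{theorem}\label{thm:ergodic}
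There are a projection $\Pi$ of finite rank and $c>0$ such that, for every $p\ge0$ and every bounded Borel $F$,
\[
 [P_tF-\Pi F]_p\le C_pe^{-ct}\|F\|_\infty,\qquad t\ge1 .
\]
Thus $(\mu_t)$ has finitely many ergodic invariant measures, and its law converges exponentially fast in total variation, uniformly in $\mu_0$. The invariant measure is unique if the equation $\pa_tm=A_0(m)$ has a globally attracting equilibrium in $\Pc$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main} and the Arzel\`a--Ascoli theorem, each $P_t$ is a compact Markov operator on the space of bounded Borel functions. We use the theorem of Yosida and Kakutani \cite{YK} for such operators. Their eigenvalues of modulus one are roots of unity, and the space splits as $E\oplus E'$, where $E$ is the finite-dimensional span of the corresponding eigenvectors and the powers of the operator decay exponentially on $E'$.

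Take this splitting for $P_1$. Both summands are invariant under $(P_t)$. Since $E\subset C(\Pc)$, the semigroup is a continuous matrix semigroup on $E$. Its generator is diagonalizable with eigenvalues $\ii\theta$, $\theta\in\R$. The number $e^{\ii\theta t}$ must be a root of unity for every $t>0$, so $\theta=0$. Hence $P_t$ is the identity on $E$. Let $\Pi$ be the projection onto $E$ along $E'$. This gives the estimate for $p=0$, and applying $P_{1/2}$ and \eqref{eq:main} gives it for all $p$.

Invariant measures lie in the range of $\Pi^*$. Distinct ergodic ones are mutually singular, so there are finitely many. By the strong Feller property their supports are disjoint \cite{DPZ}. Each support is closed and invariant under $\Phi_t(\cdot,0)$, because $\Phi_t$ is continuous and Wiener measure has full support. So a globally attracting equilibrium belongs to every support, and there is only one ergodic measure.
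\end{proof}

\section{Lamperti structure and sharpness}\label{sec:lamperti}

\subsection{State-dependent common noise}

The translation invariance can also be broken by the noise coefficient. Let $d=1$, let $\sigma_0>0$ and $b_0$ be analytic, and consider
\[
 dX_t=b_0(X_t)\,dt+\sigma_0(X_t)\circ\big(\sqrt{2\nu}\,dB_t+dW_t\big).
\]
Let $\Psi(x)=\kappa\int_0^xdy/\sigma_0(y)$ be the Lamperti map, with $\kappa$ chosen so that $\Psi(2\pi)=2\pi$. Then $\Psi(X_t)$ solves \eqref{eq:sde} with $K=0$, with $\sigma=\kappa$, with $\kappa^2\nu$ in place of $\nu$, and with $b=\kappa(b_0/\sigma_0)\circ\Psi^{-1}$. Pushforward by $\Psi$ is an isomorphism of every $H^{-s}$. So Theorem~\ref{thm:main} holds for the conditional law of $X$ whenever $\hat b(1)\hat b(2)\ne0$. This can happen with a constant $b_0$, and the smoothing is then due to the state dependence of the noise.

We do not treat the general coefficient $\sigma_0(x,\mu)$ of \cite{BEHZ2}, nor coefficients that are smooth but not analytic.

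\subsection{Optimality of the estimate}

Some condition on $b$ is necessary. If $b=K=0$, then $|\hat\mu_t(k)|=e^{-\nu|k|^2t}|\hat\mu_0(k)|$. The indicator $F$ of the uniform measure then satisfies $P_tF=F$, so there is no smoothing. The rate in \eqref{eq:main} is also sharp, up to the logarithm.

\begin{proposition}\label{prop:sharp}
Under the assumptions of Theorem~\ref{thm:main}, there is $c>0$ such that $\sup_{\|F\|_\infty\le1}[P_tF]_1\ge c\,e^{c/t}$ for all small $t$.
\end{proposition}

\begin{proof}
Let $y=\pi e_1$, and let $\mathcal O$ be the open ball of radius $1$ around $y$. The drift is bounded. Hence, for small $t$ and on the event $\{|\sigma W_t|\le1/4\}$, the conditional probability that $X$ has moved by at least $1$ at time $t$ is at most $e^{-c/t}$, whatever the starting point.

Put $\eps=4e^{-c/t}$, $\mu=\delta_0$ and $\mu'=(1-\eps)\delta_0+\eps\delta_y$. On this event, $\mu_t(\mathcal O)\le\eps/4$ and $\mu'_t(\mathcal O)\ge\eps/2$. The probability of the event tends to $1$ as $t\to0$. So $F(m)=\mathbf 1_{\{m(\mathcal O)\ge\eps/2\}}$ satisfies $P_tF(\mu')-P_tF(\mu)\ge1/2$, while $\|\mu-\mu'\|_{-s}\le C\eps$.
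\end{proof}

\appendix

\section{A Remez inequality for iterated Brownian integrals}\label{app:remez}

We use the inequality of Carbery and Wright \cite[Theorem~8]{CW}. There is an absolute constant $C$ such that every real polynomial $Y$ of degree at most $n$ in a Gaussian vector of any dimension satisfies
\begin{equation}\label{eq:CW}
 \P\big(|Y|<\eps^n\|Y\|_{L^2}\big)\le Cn\eps,\qquad\eps>0 .
\end{equation}
It passes to $L^2$ limits, so it applies to $\Ic_\psi(t)$ through Riemann sums. We also use Bernstein's bound: a polynomial $p$ of degree at most $n$ satisfies $\sup_{|\zeta|_\infty\le R}|p|\le R^n\sup_{|\zeta|_\infty\le1}|p|$ for $R\ge1$. In this appendix, constants depend only on $q$ and $\kappa$.

\begin{proof}[Proof of Lemma~\ref{lem:remez}]
\emph{Step 1: A Markovian representation.}
On $\Ec_n$, define the operators that shift all variables and that freeze the first one:
\[
 (\sS_y\psi)_l(\zeta)=\psi_l(\zeta_1+y,\dots,\zeta_l+y),\qquad(\sF_y\psi)_l(\zeta)=\psi_{l+1}(y,\zeta_1,\dots,\zeta_l),
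\]
with $\psi_{n+1}=0$. Put $\sF=\sF_0$ and $\ev(\psi)=\psi_0$. Then $\sS_y=\exp(\sum_iy^i\sD_i)$, for commuting operators $\sD_i$ that lower the degree. Moreover,
\begin{equation}\label{eq:algebra}
 \sF_y=\sS_{-y}\sF\sS_y,\qquad\ev\circ\,\sS_y=\ev,\qquad\psi_l(\zeta)=\ev(\sF_{\zeta_l}\cdots\sF_{\zeta_1}\psi).
\end{equation}
Since $\sF$ lowers the number of variables, every product of more than $2n$ of the operators $\sF,\sD_i$ vanishes.

Let $\dot\chi_t=\sF_{W_t}\chi_t$ with $\chi_0=\psi$, and put $\psi^t=\sS_{W_t}\chi_t$. The Picard series for $\chi_t$ and \eqref{eq:algebra} show that $\Ic_\psi(t)=\ev(\psi^t)$. By It\^o's formula,
\begin{equation}\label{eq:linear}
 d\psi^t=\hat\sF\psi^t\,dt+\sum_i\sD_i\psi^t\,dW^i_t,\qquad\hat\sF=\sF+\frac12\sum_i\sD_i^2 .
\end{equation}
In particular, $u\mapsto\Ic_\psi(t+u)$ is the functional $\Ic_{\psi^t}$ computed along $W_{t+\cdot}-W_t$.

Let $\Omega_n=\{\sup_{t\le1}|W_t|_\infty\le n\}$. For $|y|_\infty\le n$ and $|y_j|_\infty\le n$, Bernstein's bound gives $\|\sS_y\|\le(1+n)^n$ and $\|\sF_{y_l}\cdots\sF_{y_1}\|\le n^n$. We apply the latter to the Picard series of $\psi\mapsto\chi_t$ and of its inverse. On $\Omega_n$, this gives
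\begin{equation}\label{eq:twosided}
 |\Ic_\psi(t)|\le e\,n^n\|\psi\|,\qquad\|\psi^t\|\ge n^{-Cn}\|\psi\|,\qquad t\le1 .
\end{equation}

\medskip
\noindent\emph{Step 2: A lower bound in mean square.}
Let $Q^2=\int_0^1\E\,\Ic_\psi(t)^2\,dt$. We claim that $\|\psi\|\le n^{Cn}Q$.

Iterating the variation of constants formula in \eqref{eq:linear} gives a Wiener chaos expansion of $\Ic_\psi(t)$, which stops at order $n$. Its kernels, as functions of the gaps $u_0,\dots,u_j$ between successive times, are
\[
 p_{i_1\dots i_j}(u)=\ev\big(e^{u_j\hat\sF}\sD_{i_j}\cdots e^{u_1\hat\sF}\sD_{i_1}e^{u_0\hat\sF}\psi\big).
\]
By It\^o's isometry,
\[
 Q^2=\sum_{j=0}^n\sum_{i_1,\dots,i_j}\int_{u_0,\dots,u_j\ge0,\ u_0+\dots+u_j\le1}p_{i_1\dots i_j}(u)^2\,du .
\]
Each kernel is a polynomial of total degree at most $2n$ in at most $n+1$ variables. Its domain of integration contains the cube $[0,1/(n+1)]^{j+1}$. Rescale this cube to the unit cube, and expand the kernel in products of orthonormal Legendre polynomials. At most $2^{3n+1}$ products occur. The orthonormal Legendre polynomial of degree $k$ on $[0,1]$ has coefficients whose moduli add up to at most $12^k$. Hence every coefficient of $p_{i_1\dots i_j}$ is at most $n^{Cn}Q$ in modulus.

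These coefficients are the numbers $\ev(\hat\sF^{k_j}\sD_{i_j}\cdots\sD_{i_1}\hat\sF^{k_0}\psi)/(k_0!\cdots k_j!)$, with $\sum k_i\le2n$. Therefore $|\ev(\mathsf w\psi)|\le n^{Cn}Q$ for every word $\mathsf w$ in $\hat\sF,\sD_1,\dots,\sD_q$. A nonzero word in $\sF,\sD_1,\dots,\sD_q$ contains $\sF$ at most $n$ times. Substituting $\sF=\hat\sF-\frac12\sum_i\sD_i^2$ extends the bound to such words. Finally, \eqref{eq:algebra} gives
\[
 \psi_l(\zeta)=\ev\big(\sF\sS_{\zeta_l-\zeta_{l-1}}\cdots\sF\sS_{\zeta_2-\zeta_1}\sF\sS_{\zeta_1}\psi\big).
\]
Expanding the exponentials $\sS$ costs a factor of at most $e^{2qn}$ when $|\zeta|_\infty\le1$. This proves the claim.

\medskip
\noindent\emph{Step 3: A fixed element $\psi\ne0$.}
By Step~2, there is a deterministic $t\le1$ with $\|\Ic_\psi(t)\|_{L^2}\ge n^{-Cn}\|\psi\|$. Taking $\eps=1/(2Cn)$ in \eqref{eq:CW} gives
\[
 \P\Big(\sup_{t\le1}|\Ic_\psi(t)|\le n^{-Cn}\|\psi\|\Big)\le\frac12 .
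\]
Let $N=n^{\kappa+2}$. Brownian scaling from $[0,1/N]$ to $[0,1]$ replaces $\psi_l$ by $N^{-l}\psi_l(N^{-1/2}\,\cdot)$. By Bernstein's bound, this reduces the norm by a factor of at most $N^{3n/2}$. So the same inequality holds for the supremum over $[0,1/N]$, with a larger $C$.

We apply it successively on the intervals $[j/N,(j+1)/N]$, $0\le j<N$, to the elements $\psi^{j/N}$. By the Markov property of Step~1 and by \eqref{eq:twosided}, there is $C_2$ such that
\begin{equation}\label{eq:fixed}
 \P\Big(\Omega_n\cap\Big\{\sup_{t\le1}|\Ic_\psi(t)|\le n^{-C_2n}\|\psi\|\Big\}\Big)\le2^{-N}.
\end{equation}

\medskip
\noindent\emph{Step 4: Uniformity over $\Sc$.}
Put $\eps=n^{-C_2n}/(2e\,n^n)$. The unit sphere of $\Sc$ has an $\eps$-net with at most
\[
 (3/\eps)^{n^\kappa}\le\exp(Cn^{\kappa+1}\log n)
\]
points. On $\Omega_n$, suppose that the event in \eqref{eq:fixed} fails at every point of the net. By linearity and the first bound in \eqref{eq:twosided}, we then have $\sup_{t\le1}|\Ic_\psi(t)|\ge n^{-C_2n}/2$ on the whole unit sphere. The remaining probability is at most
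\[
 4qe^{-n^2/2}+\exp\big(Cn^{\kappa+1}\log n-n^{\kappa+2}\log2\big),
\]
which is less than $e^{-n}$ for large $n$.
\end{proof}

\section{Flow estimates for the transformed equation}\label{app:flow}

The estimates of this appendix are deterministic and uniform in the path $w$.

\begin{lemma}\label{lem:flow}
For $\tau\le1$, the map $(\mu,w)\mapsto m_\tau(\mu,w)$ extends to a $C^\infty$ map $\H\times C([0,\tau];\R^q)\to\H$ that preserves total mass. At points with $\mu\in\Pc$, each of its derivatives is bounded uniformly in $(\tau,\mu,w)$, and the first derivatives are $J$ and \eqref{eq:R}. Moreover, $\|J_{t,u}\|_{\H\to\H}\le C$ for $t\le u\le1$. If $F\in C_b^\infty(\H)$, then $P_\tau F$ is the restriction of a function in $C_b^\infty(\H)$, with bounds uniform in $\tau\le1$.
\end{lemma}

\begin{proof}
Multiply the last term of \eqref{eq:A} by $\chi(\|m\|_{-s}^2)$. Here $\chi$ is smooth, compactly supported, and equal to $1$ near $[0,\sup_\Pc\|\cdot\|_{-s}^2]$. This changes nothing near $\Pc$.

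The modified field is $\nu\Delta m+\mathcal N(z,m)$, where $\mathcal N:\R^q\times\H\to H^{-s-1}$ is smooth and has mass zero. Each derivative of $\mathcal N$ is bounded by $C(1+\|m\|_{-s})$, and those involving $m$ are bounded. The heat semigroup maps $H^{-s-1}$ to $\H$ with norm at most $Ct^{-1/2}$ for $t\le1$. Hence the equation
\[
 m_t=e^{t\nu\Delta}\mu+\int_0^te^{(t-u)\nu\Delta}\mathcal N(w_u,m_u)\,du
\]
has a unique solution in $C([0,\tau];\H)$. For $\mu\in\Pc$ it is the solution of \eqref{eq:pathwise}.

By the implicit function theorem, the solution is smooth in $(\mu,w)$. Each derivative solves a linear Volterra equation with kernel of size $C(t-u)^{-1/2}$, whose source involves only derivatives of lower order. Induction and the singular Gronwall inequality give the stated bounds. They also show that the derivatives in $\mu$ alone are bounded for all $\mu\in\H$. Since $\sT_{\sigma W_\tau}$ is a linear isometry, the last claim follows by differentiating under the expectation.
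\end{proof}

\begin{lemma}\label{lem:analytic}
Let $\tau\le1$ and $\mu\in\Pc$. Then $m_{\tau/3}\ge e^{-C/\tau}$. If $f\in H^s$ and $f_t=J_{t,\tau}^*f$, then $|f_t|_{2r}\le e^{C/\tau}\|f\|_s$ for $t\le2\tau/3$.
\end{lemma}

\begin{proof}
The drift $b_{w_t}+K*m_t$ is bounded by $\|b\|_\infty+\|K\|_\infty$. Aronson's estimate \cite{Aronson} bounds the transition density of the corresponding diffusion on $\R^d$ from below by $ct^{-d/2}e^{-C|x-y|^2/t}$, for $t\le1$. This gives the first claim.

For the second, we use a growing analytic weight, as in \cite{FT}. The adjoint equation is $-\pa_tf_t=\nu\Delta f_t+\mathcal G_tf_t$, where
\[
 \mathcal G_tf(y)=(b_{w_t}+K*m_t)(y)\cdot\nabla f(y)+\int K(x-y)\cdot\nabla f(x)\,m_t(dx).
\]
By \eqref{eq:products}, $|\mathcal G_tf|_\lambda\le C|\nabla f|_\lambda$ for $\lambda\le2r$. Put $\kappa=6r/\tau$ and $\lambda(u)=\min(\kappa u,2r)$, and let
\[
 \omega(u)=e^{-\kappa^2u/(2\nu)}\sum_k(1+|k|)\,e^{\lambda(u)|k|}\,|\hat f_{\tau-u}(k)| .
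\]
We have $\kappa|k|-\nu|k|^2\le\kappa^2/(2\nu)-\nu|k|^2/2$, and $(1+|k|)e^{-\nu|k|^2u/2}\le Cu^{-1/2}$ for $u\le1$. So Duhamel's formula gives
\[
 \omega(u)\le\omega(0)+C\int_0^u(u-u')^{-1/2}\omega(u')\,du' .
\]
Applied to the Picard iterates, this estimate shows that $\omega$ is finite and that $\omega(u)\le C\omega(0)$. Since $s>d/2+1$, we have $\omega(0)\le C\|f\|_s$. For $u\ge\tau/3$ we have $\lambda(u)=2r$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:brackets}
The fields \eqref{eq:V} are holomorphic in $(z_1,\dots,z_l)$ on the strip $|\operatorname{Im}z_j|_\infty\le r_1$, and they satisfy \eqref{eq:Lambda}. For each such field $V$ and $t\le2\tau/3$,
\[
 \frac d{dt}\langle f_t,V(m_t)\rangle=\langle f_t,[A_{w_t},V](m_t)\rangle .
\]
\end{lemma}

\begin{proof}
We use the Cauchy--Kovalevskaya device of sharing a fixed loss of analyticity among many operators. Let $E_\lambda$ be the Banach space of Fourier series with finite norm $|\cdot|^*_\lambda$. These spaces increase with $\lambda$. For a field written as a finite sum $V(m)=\sum_\alpha V_\alpha(m,\dots,m)$ of multilinear terms, set
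\[
 N_\eps(V)=\sum_\alpha\ \sup_{0\le\lambda\le2r-\eps}\|V_\alpha\|_{E_\lambda\times\dots\times E_\lambda\to E_{\lambda+\eps}} .
\]
On the strip, $|b_z|_{2r}+|\pa_ib_z|_{2r}\le C|b|_{4r}$. Together with \eqref{eq:products} and $|k|^je^{-\eps|k|}\le C\eps^{-j}$ for $j=1,2$, this gives
\[
 N_\eps(A_z)+N_\eps(\pa_iA_z)\le C\eps^{-2},\qquad0<\eps\le r .
\]
Both fields are holomorphic in $z$.

If $V$ has degree at most $j$, then $[A_z,V]$ has degree at most $j+1$. It is a sum of substitutions of $A_z$ into one of at most $j$ slots of $V$, and of $V$ into one of at most two slots of $A_z$. Hence
\[
 N_{\eps+\eps'}([A_z,V])\le(j+2)\,N_\eps(A_z)\,N_{\eps'}(V).
\]
Giving each of the $l$ factors the loss $\eps=r/l$, we obtain
\[
 N_r(V^i_{z_1,\dots,z_l})\le(l+1)!\,(Cl^2)^l .
\]
Since $|m|_0^*=1$ on $\Pc$, this is \eqref{eq:Lambda}.

Finally, $t\mapsto m_t$ is $C^1$ in $E_\eps$ for every $\eps>0$, so $t\mapsto V(m_t)$ is $C^1$ in $E_{3r/2}$. By Lemma~\ref{lem:analytic} and the adjoint equation, $t\mapsto f_t$ is $C^1$ for the norm $|\cdot|_{3r/2}$ on $[0,2\tau/3]$, with $\pa_tf_t=-DA_{w_t}(m_t)^*f_t$. The product rule gives the stated identity.
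\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Aronson} D. G. Aronson. Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa}, 22:607--694, 1968.

\bibitem{BT} F. Baudoin and J. Teichmann. Hypoellipticity in infinite dimensions and an application in interest rate theory. \emph{Ann. Appl. Probab.}, 15:1765--1777, 2005.

\bibitem{BCEQTZ} E. Bayraktar, H. Cheung, I. Ekren, J. Qiu, H. M. Tai, and X. Zhang. Viscosity solutions of fully second-order HJB equations in the Wasserstein space. arXiv:2501.01612, 2025.

\bibitem{BEHZ1} E. Bayraktar, I. Ekren, X. He, and X. Zhang. Comparison for semi-continuous viscosity solutions for second-order PDEs on the Wasserstein space. \emph{J. Differential Equations}, 455:113963, 2026.

\bibitem{BEHZ2} E. Bayraktar, I. Ekren, X. He, and X. Zhang. A comparison principle for Wasserstein PDEs with state- and law-dependent common noise. arXiv:2606.04377, 2026.

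\bibitem{BEZ} E. Bayraktar, I. Ekren, and X. Zhang. Comparison of viscosity solutions for a class of second-order PDEs on the Wasserstein space. \emph{Comm. Partial Differential Equations}, 50:570--613, 2025.

\bibitem{BD} M. Bou\'e and P. Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.}, 26:1641--1659, 1998.

\bibitem{CW} A. Carbery and J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 8:233--248, 2001.

\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry, and P.-L. Lions. \emph{The Master Equation and the Convergence Problem in Mean Field Games}. Princeton University Press, 2019.

\bibitem{CJ} P. Cardaliaguet and B. Jourdain. Regularization of a mean-field SDE by an additive common noise: the conditional expectation case. arXiv:2605.11785, 2026.

\bibitem{CD2} R. Carmona and F. Delarue. \emph{Probabilistic Theory of Mean Field Games with Applications II}. Springer, 2018.

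\bibitem{ChowGangbo} Y. T. Chow and W. Gangbo. A partial Laplacian as an infinitesimal generator on the Wasserstein space. \emph{J. Differential Equations}, 267:6065--6117, 2019.

\bibitem{DPZ} G. Da Prato and J. Zabczyk. \emph{Ergodicity for Infinite Dimensional Systems}. Cambridge University Press, 1996.

\bibitem{DJS} S. Daudin, J. Jackson, and B. Seeger. Well-posedness of Hamilton--Jacobi equations in the Wasserstein space: non-convex Hamiltonians and common noise. \emph{Comm. Partial Differential Equations}, 50:1--52, 2025.

\bibitem{Delarue} F. Delarue. Restoring uniqueness to mean-field games by randomizing the equilibria. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 7:598--678, 2019.

\bibitem{DH} F. Delarue and W. R. P. Hammersley. Rearranged stochastic heat equation. \emph{Probab. Theory Related Fields}, 191:41--102, 2025.

\bibitem{DO} F. Delarue and Y. Ouknine. Intrinsic regularization by noise for $1d$ mean field games. arXiv:2401.13844, 2024.

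\bibitem{EH} J.-P. Eckmann and M. Hairer. Uniqueness of the invariant measure for a stochastic PDE driven by degenerate noise. \emph{Comm. Math. Phys.}, 219:523--565, 2001.

\bibitem{EPQ} N. El Karoui, S. Peng, and M. C. Quenez. Backward stochastic differential equations in finance. \emph{Math. Finance}, 7:1--71, 1997.

\bibitem{FT} C. Foias and R. Temam. Gevrey class regularity for the solutions of the Navier--Stokes equations. \emph{J. Funct. Anal.}, 87:359--369, 1989.

\bibitem{GH} A. Gerasimovi\v cs and M. Hairer. H\"ormander's theorem for semilinear SPDEs. \emph{Electron. J. Probab.}, 24, 2019.

\bibitem{HM06} M. Hairer and J. C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.}, 164:993--1032, 2006.

\bibitem{HM11} M. Hairer and J. C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.}, 16:658--738, 2011.

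\bibitem{Hormander} L. H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.}, 119:147--171, 1967.

\bibitem{LR} G. Lebeau and L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations}, 20:335--356, 1995.

\bibitem{Martini} M. Martini. Kolmogorov equations on spaces of measures associated to nonlinear filtering processes. \emph{Stochastic Process. Appl.}, 161:385--423, 2023.

\bibitem{Marx} V. Marx. Infinite-dimensional regularization of McKean--Vlasov equation with a Wasserstein diffusion. arXiv:2002.10157, 2020.

\bibitem{MP} J. C. Mattingly and \'E. Pardoux. Malliavin calculus for the stochastic 2D Navier--Stokes equation. \emph{Comm. Pure Appl. Math.}, 59:1742--1790, 2006.

\bibitem{Norris} J. Norris. Simplified Malliavin calculus. In \emph{S\'eminaire de Probabilit\'es XX}, Lecture Notes in Math. 1204, pages 101--130. Springer, 1986.

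\bibitem{Nualart} D. Nualart. \emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.

\bibitem{Ocone} D. Ocone. Stochastic calculus of variations for stochastic partial differential equations. \emph{J. Funct. Anal.}, 79:288--331, 1988.

\bibitem{YK} K. Yosida and S. Kakutani. Operator-theoretical treatment of Markoff's process and mean ergodic theorem. \emph{Ann. of Math.}, 42:188--228, 1941.

\end{thebibliography}
\end{document}
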